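\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem*{main}{Critical KAM Theorem}
\newtheorem*{pers}{Persistence Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem*{step}{Step Lemma}
\newtheorem*{iter}{Iterative Lemma}
\newtheorem{lem}{Lemma}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}

\title{Critical KAM flows on tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
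For every large $n$ we construct a vector field on the $n$-torus, given by a trigonometric polynomial of degree one, whose flow is topologically conjugate to a linear flow with diophantine frequencies of type $n-1$, but whose invariant measure is singular. The conjugacy and its inverse are H\"older continuous with exponent exponentially close to~$1$, and neither is Lipschitz. So the global linearization theorem of Herman and Yoccoz fails in high dimensions in the analytic category. This behaviour has finite codimension among analytic vector fields. It is governed by a nontrivial fixed point of a renormalization operator, which we obtain without computer assistance by using the dimension as a large parameter.
\end{abstract}

Let $\T^n=\R^n/2\pi\Z^n$, with coordinates $x_0,\dots,x_{n-1}$, and let
\[
  N=\sum_{i=0}^{n-1}\omega_i\partial_i
\]
be a constant vector field whose frequencies are diophantine with exponent~$\tau$. That is, $|\ip{k,\omega}|\,|k|^\tau$ is bounded away from zero for $0\ne k\in\Z^n$, where $|k|=|k_0|+\dots+|k_{n-1}|$.

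By the theorem of Arnold and Moser \cite{Ar,Mo}, every small perturbation of $N$ becomes differentiably conjugate to $N$ after subtraction of a suitable constant. Much effort has gone into finding the weakest possible meaning of `small'. For $\tau=n-1$, P\"oschel \cite{Po} measures $n$ derivatives in a norm of $L^2$-type, and Paulusch \cite{Pa} works with Dini continuous derivatives of order~$n$. This paper is about the complementary question: what is left of the theorem when the perturbation is analytic, but not small in such a norm?

For $n=2$ the smallness condition can be dropped. By the theorem of Herman and Yoccoz \cite{H79,Yo}, an analytic circle diffeomorphism with diophantine rotation number is analytically conjugate to a rotation. For $n\ge3$ the rotation vector does not even determine the topological type of the flow~\cite{H83}. So one assumes that a topological conjugacy is given, and asks whether it has to be smooth. For diffeomorphisms this is the first question in the problem list of Fayad and Krikorian~\cite{FK}.

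We show that in high dimensions the answer is no, even for the simplest analytic perturbations. Call a vector field on $\T^n$ with flow $\varphi^t$ \emph{critical}, if there is a homeomorphism $\Psi$ of $\T^n$ such that
\begin{itemize}
\item[(i)] $\varphi^t(\Psi(x))=\Psi(x+t\omega)$ for all $x$ and $t$,
\item[(ii)] $\Psi$ and $\Psi^{-1}$ are H\"older continuous with exponent $1-\e^{-n/5}$,
\item[(iii)] the image of Lebesgue measure under $\Psi$ is singular.
\end{itemize}
The measure in (iii) is the only invariant probability measure of the flow. Hence no conjugacy to a linear flow is Lipschitz continuous, in either direction. There is no $C^1$-equivalence of orbits either, since it would produce a continuous invariant density.

Our frequencies come from the equation
\[
  z^n=11z+1 .
\]
It has a root $\beta$ near $-1/11$ and a root $\mu$ slightly larger than~$1$. We set
\[
  \omega=(1,\beta,\dots,\beta^{n-1}),\qquad v=(1,\mu,\dots,\mu^{n-1}),
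\]
and we identify vectors with constant vector fields.

\begin{main}
For all sufficiently large $n$ the frequencies $\omega$ are diophantine with exponent $n-1$, and there are real numbers $c,c_0,\dots,c_{n-1}$ of modulus less than $\e^{-n/5}$ such that
\[
  N+(c+c_0\cos x_0+\dots+c_{n-1}\cos x_{n-1})\,v
\]
is critical.
\end{main}

Critical vector fields are not isolated. They obey a KAM theorem of their own, with a finite dimensional modifying term.

\begin{pers}
For all sufficiently large $n$ there are a trigonometric polynomial vector field $P$, a finite dimensional space $E$ of such vector fields, and $s>0$ with the following property. For every real analytic vector field $Q$ that is sufficiently small on the strip $|\operatorname{Im}x|<s$ there is a modifying term $Y\in E$ such that $N+P+Q-Y$ is critical. This term is an analytic function of $Q$ and vanishes for $Q=0$.
\end{pers}

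Passing to time-$t$-maps we obtain the following.

\begin{cor}
For all sufficiently large $n$ there are real analytic diffeomorphisms of\/ $\T^n$ that are topologically conjugate to a diophantine translation and have no absolutely continuous invariant probability measure. They can be chosen arbitrarily close to the identity on any given complex strip.
\end{cor}

In high dimensions this answers Question~1 of \cite{FK} in the negative, as well as its semi-local version, which is part of Question~3 there. We shall also see that critical trigonometric polynomials come arbitrarily close to $N$ in $C^r$ for every integer $r\le0.96\,n$. So the $n$ derivatives of the local theory cannot be reduced by much, even for analytic perturbations whose flow is known to be topologically linear.

We know of no earlier analytic examples of this kind. The torus diffeomorphisms of McSwiggen \cite{Mc} and of Passeggi and Sambarino \cite{PS} have finite smoothness. They are semi-conjugate but not conjugate to a translation, and so are the analytic ones of Wang and Yang~\cite{WY}. Critical circle maps have singular invariant measures \cite{Kh}, but they are not diffeomorphisms. Closest in spirit are the critical invariant tori of Hamiltonian systems with two degrees of freedom. They were predicted by the renormalization theory of Escande and Doveil \cite{ED} and MacKay \cite{Ma}, and constructed by Koch \cite{K04,K08} with the help of a computer. There the torus itself is not smooth, whereas here the torus and the flow on it are both analytic.

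The proof uses a renormalization operator of the kind introduced by Koch \cite{K99} and adapted to flows on tori by Lopes Dias~\cite{LD}. The new point is that for our frequencies it has a nontrivial fixed point at a distance from $N$ that is exponentially small in~$n$, and hence within reach of perturbation theory. A limit of a parameter was used in a similar way for period doubling by Collet, Eckmann and Lanford~\cite{CEL}. The method needs special frequencies and a very large dimension, which we have not tried to estimate. It says nothing about analytic flows on~$\T^3$.

\section{Frequencies and Norms}

From now on $n$ is sufficiently large. We write $O(\delta)$ for a quantity bounded by $n^c\delta$ with an absolute constant~$c$. The letter $C$ denotes constants that may depend on $n$ in any way.

\begin{lem}\label{roots}
The polynomial $z^n-11z-1$ has exactly one root $\beta$ in the closed unit disc and exactly one positive root~$\mu$. All its roots are simple and of modulus at most~$\mu$. We have $\beta\to-1/11$ and $\mu^n\to12$ as $n\to\infty$, and
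\[
  |\ip{k,\omega}|\ge(13|k|)^{1-n},\qquad 0\ne k\in\Z^n .
\]
\end{lem}

\begin{proof}
On the unit circle $|11z|>|z^n-1|$. By Rouch\'e's theorem there is exactly one root $\beta$ in the disc. It is real, and $11\beta=\beta^n-1$ gives its limit. By Descartes' rule there is exactly one positive root~$\mu$. It exceeds $1$ and tends to~$1$, whence $\mu^n=11\mu+1\to12$. Every root satisfies $|z|^n\le11|z|+1$, and so $|z|\le\mu$.

The polynomial is irreducible. Otherwise it would have a monic integer factor with constant term $\pm1$ and all roots outside the closed unit disc. So the roots are simple, and $\ip{k,\omega}=\sum k_i\beta^i$ is a nonzero algebraic integer. Its norm has modulus at least~$1$, and the other $n-1$ factors of this norm are bounded by $\mu^n|k|\le13|k|$.
\end{proof}

We set
\[
  b=|\beta|,\qquad \lambda=\mu/\beta,\qquad \ep=b^{n/11}.
\]
Then $\ep\le\e^{-0.21n}$, so $O(\ep^c)\to0$ as $n\to\infty$ for each fixed $c>0$. Also,
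\begin{equation}\label{lam}
  \ep^{-11i/n}\le|\lambda|^i\le13\,\ep^{-11i/n},\qquad 0\le i\le n .
\end{equation}

A \emph{weight} is an even, subadditive function $w\colon\Z^n\to[0,\infty)$ with $w(0)=0$. For a complex valued function or vector field $f=\sum_k f_ke_k$, where $e_k=\e^{\ii\ip{k,x}}$, we use the two norms
\[
  |f|_w=\sum_k|f_k|\,\ep^{-w(k)}\e^{|k|/n},\qquad
  \|f\|_w=\sum_k|f_k|\,\ep^{-w(k)}\e^{2|k|/n}.
\]
Vector coefficients are measured in the maximum norm, so $|v|\le13$. Both norms are submultiplicative. Already for $w=0$ they control any fixed number of derivatives, up to a power of~$n$.

\begin{lem}\label{comp}
If $|u|_w$ and $|u'|_w$ are at most $1/2n$, then
\[
  |f\circ(I+u)|_w\le\|f\|_w,\qquad
  |f\circ(I+u)-f\circ(I+u')|_w\le n\|f\|_w|u-u'|_w .
\]
\end{lem}

\begin{proof}
We have $e_k\circ(I+u)=e_k\exp(\ii\ip{k,u})$ and $|\ip{k,u}|_w\le|k|/2n$. So the exponential has norm at most $\e^{|k|/2n}$, and the difference of two such exponentials has norm at most
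\[
  |k|\,\e^{|k|/2n}|u-u'|_w\le n\,\e^{|k|/n}|u-u'|_w .
\]
Now sum over $k$.
\end{proof}

We need the following weights, none of which involves $k_0$:
\begin{align*}
  \ell_1(k)&=\sum_{i\ge1}\bigl(0.99+8.8\,i/n\bigr)|k_i|,\\
  \ell_2(k)&=\sum_{i\ge1}\bigl(0.8(1-b^i)+6\,i/n\bigr)|k_i|,\\
  \ell_3(k)&=\sum_{i\ge1}\bigl(0.99+11\,i/n\bigr)|k_i| .
\end{align*}
The first is suited to short modes and the second to long ones. We mostly work with their combination
\[
  \ell=\min(\ell_1,\ \ell_2+3.2).
\]
Let $\one_0,\dots,\one_{n-1}$ be the unit vectors of $\Z^n$, and set
\[
  [k]=|k_1|+\dots+|k_{n-1}|,\qquad k_*=(1,11,0,\dots,0).
\]

\begin{lem}\label{weight}
The function $\ell$ is a weight, and $\ell_2\le\ell\le\ell_1\le\ell_3$. It agrees with $\ell_1$ at $k_*$ and at all~$\one_i$. If $\ell(k)=\ell_1(k)$, then $[k]\le16$.
\end{lem}

\begin{proof}
We have
\[
  \ell_1(k)-\ell_2(k)=\sum_{i\ge1}\bigl(0.19+0.8\,b^i+2.8\,i/n\bigr)|k_i| .
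\]
This is nonnegative, less than $3.2$ at $k_*$ and at the $\one_i$, and greater than $3.2$ for $[k]\ge17$. It remains to check subadditivity for a pair $k,l$. This is clear if $\ell=\ell_1$ at both points. If, say, $\ell(k)=\ell_2(k)+3.2$, then
$\ell(k+l)\le\ell_2(k)+\ell_2(l)+3.2\le\ell(k)+\ell(l)$.
\end{proof}

\section{Small Divisors and Rescaling}

We never divide by a really small divisor. Instead we keep all modes in
\[
  \cS=\bigl\{k\in\Z^n:\ k_0=0\ \text{ or }\ |\ip{k,\omega}|\le|k|/n^2\bigr\},
\]
and enlarge their divisors by rescaling. Let $\Pi$ be the projection onto these modes. Note that $k_*\in\cS$, since $\ip{k_*,\omega}=\beta^n$.

The rescaling uses the hyperbolic automorphism
\[
  A(x_0,\dots,x_{n-1})=(x_1,\dots,x_{n-1},\,x_0+11x_1)
\]
of $\T^n$. Its eigenvalues are the roots in Lemma~\ref{roots}, and $A\omega=\beta\omega$, $Av=\mu v$. It acts on modes by $e_k\circ A^{-1}=e_{k'}$, where
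\[
  k'=(k_1-11k_0,\ k_2,\dots,k_{n-1},\ k_0).
\]
In particular, $\one_i'=\one_{i-1}$ for $i\ge1$, and $k_*'=\one_{n-1}$.

\begin{lem}\label{shift}
For $k\in\cS$ we have $|k|\le2[k]$ and
\[
  \|e_{k'}\|_\ell\le\ep^{|k_0|}\,0.28^{[k]}\,|e_k|_\ell .
\]
\end{lem}

\begin{proof}
Every $k\in\cS$ satisfies $|k_0|\le\sum_{i\ge1}b^i|k_i|+|k|/n^2$. This gives $|k_0|\le[k]$, hence $|k|\le2[k]$, and then
\begin{equation}\label{k0}
  |k_0|\le\sum_{i\ge1}b^i|k_i|+2[k]/n^2 .
\end{equation}
We claim that
\begin{equation}\label{gain}
  \ell(k)-\ell(k')\ge|k_0|+5.9\,[k]/n .
\end{equation}
As $0.8(b^{-1}-1)\ge7.8$, the definition of $\ell_2$ gives
\[
  \ell_2(k)-\ell_2(k')\ge7.8\sum_{i\ge1}b^i|k_i|+6\,[k]/n-6.8\,|k_0| .
\]
By \eqref{k0} this is at least $|k_0|+5.9\,[k]/n$. So \eqref{gain} holds if $\ell(k)=\ell_2(k)+3.2$.

Otherwise $\ell(k)=\ell_1(k)$ and $[k]\le16$. We have
\[
  \ell_1(k)-\ell_1(k')\ge0.99\,|k_1|+8.8\,[k]/n-9.79\,|k_0| ,
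\]
which settles the case $k_0=0$. If $k_0\ne0$, then $|k_0|=1$ by~\eqref{k0}. Moreover $|k_1|\ge11$, for otherwise the right hand side of \eqref{k0} would be at most $10b+6b^2+32/n^2<1$. As $10.89-9.79>1$, we again obtain~\eqref{gain}.

Finally, $|k'|\le12|k|\le24[k]$. Therefore
\[
  \|e_{k'}\|_\ell\le\ep^{|k_0|}\bigl(\ep^{5.9/n}\e^{48/n}\bigr)^{[k]}|e_k|_\ell ,
\]
and the term in parentheses tends to $11^{-5.9/11}<0.277$.
\end{proof}

It follows that
\[
  \cL P=\beta^{-1}A\,P\circ A^{-1}
\]
is a compact operator from the range of $\Pi$, with the norm $|\cdot|_\ell$, to the vector fields with the norm $\|\cdot\|_\ell$. For a function $p$ we have $\cL(pv)=\lambda\,(p\circ A^{-1})\,v$.

Next we remove the modes outside~$\cS$. A transformation $\Phi=I+u$ satisfies $\Phi^*(N+P)=N+\tilde P$ if and only if
\begin{equation}\label{conj}
  \partial_\omega u+\tilde P+Du\cdot\tilde P=P\circ(I+u).
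\end{equation}

\begin{lem}\label{elim}
Let $w$ be any weight. For $\|P\|_w<n^{-4}$ equation \eqref{conj} has a solution $u$, $\tilde P=\cE(P)$ with $\Pi u=0$ and $\Pi\tilde P=\tilde P$. It is holomorphic in $P$ and independent of~$w$, and $W=\partial_\omega u+\tilde P$ satisfies
\[
  |W|_w\le2\|P\|_w,\qquad |W-P|_w=O(\|P\|_w^2).
\]
The map $\cE$ commutes with translations and with complex conjugation, and it preserves evenness. If $P=pv$, then $u=\phi v$ and $\tilde P=\tilde pv$ with functions $\phi$ and~$\tilde p$. If $\Pi P=P$, then $u=0$ and $\tilde P=P$. If $P$ is real, then $I+u$ is an analytic diffeomorphism of\/~$\T^n$.
\end{lem}

\begin{proof}
We take $W$ as the unknown, and put $\tilde P=\Pi W$ and $u=\partial_\omega^{-1}(I-\Pi)W$. By the definition of $\cS$ we have $|k||u_k|\le n^2|W_k|$. Hence
\[
  |u|_w\le n^2|W|_w,\qquad |Du\cdot\tilde P|_w\le n^2|W|_w^2 .
\]
Equation \eqref{conj} becomes
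\[
  W=P\circ(I+u)-Du\cdot\tilde P .
\]
Consider the ball $|W|_w\le2n^{-4}$. By Lemma~\ref{comp} the right hand side is bounded there by $\|P\|_w+n^2|W|_w^2$, and its Lipschitz constant is at most $n^{-1}+4n^{-2}$. So it is a contraction of this ball. Its fixed point satisfies $|W|_w\le2\|P\|_w$ and
\[
  |W-P|_w\le n^3\|P\|_w|W|_w+n^2|W|_w^2 .
\]
The fixed point is the uniform limit of the iterates of $W=0$. These do not depend on $w$, and they have all the stated properties of holomorphy and symmetry. If $\Pi P=P$, then $W=P$ is the fixed point. Lastly, $\sup|Du|\le2n^{-2}$.
\end{proof}

We need two refinements. Let $M$ denote the mean value with respect to the single angle~$x_0$, and write
\[
  \cE(P)=MP+\cF(P)+\cQ(P),
\]
where $\cF(P)=(I-M)\cE(P)$ and $\cQ(P)=M(\cE(P)-P)$.

\begin{lem}\label{mean}
If $\|P\|_w\le n^{-4}/4$ and $\delta=\|P-MP\|_w$, then
\[
  |\cF(P)|_w=O(\delta),\qquad |\cQ(P)|_w=O(\delta^2).
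\]
\end{lem}

\begin{proof}
Let $\hat P=P-MP$. We have $\cE(MP)=MP$, so we may assume $\delta>0$. The map $t\mapsto\cE(MP+t\hat P)$ is holomorphic and bounded by $1$ on the disc of radius $n^{-4}/2\delta\ge2$. By Cauchy's estimate,
\[
  \cE(P)=MP+D\cE(MP)\hat P+O(\delta^2),
\]
and the middle term is $O(\delta)$. The operator $D\cE(MP)$ commutes with translations in $x_0$, because they fix~$MP$. So it commutes with $M$, and $M$ annihilates the middle term.
\end{proof}

The second refinement gives the strength of the resonance~$k_*$. Set
\[
  \kappa=(\mu-1)\prod_{m=1}^{9}(1+m\mu)\Big/\prod_{m=1}^{10}(1+m\beta).
\]
By Lemma~\ref{roots}, $n\kappa$ has a finite positive limit as $n\to\infty$.

\begin{lem}\label{coef}
Let $p=\sum_{|k|=1}p_ke_k$ with $|p_k|\le\delta\le n^{-6}$, and let $\cE(pv)=\tilde pv$. Then
\[
  \tilde p_{k_*}=\kappa\,p_{\one_0}\,p_{\one_1}^{11}+O(\delta^{13}).
\]
\end{lem}

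\begin{proof}
The coefficient $\tilde p_{k_*}$ is a holomorphic function of the $2n$ variables $p_k$, and it is bounded by $1$ for $|p_k|\le2n^{-6}$. As $\cE$ commutes with translations, its Taylor series contains only monomials whose modes add up to~$k_*$. The only such monomial of degree at most $12$ is $p_{\one_0}p_{\one_1}^{11}$. By Cauchy's estimate the remaining terms contribute $O(\delta^{13})$.

To find the coefficient of this monomial, take $p=s\e^{\ii x_0}+t\e^{\ii x_1}$. Equation \eqref{conj} reads
\[
  \partial_\omega\phi+\tilde p\,(1+\partial_v\phi)=p\circ(I+\phi v).
\]
At $s=0$ we have $\phi=0$ and $\tilde p=t\e^{\ii x_1}$. So the $s$-derivatives $\psi$ of $\phi$ and $q$ of $\tilde p$ at $s=0$ satisfy
\[
  \partial_\omega\psi+q+t\e^{\ii x_1}(\partial_v\psi-\ii\mu\psi)=\e^{\ii x_0}.
\]
By translation symmetry they contain only the modes $(1,m,0,\dots,0)$ with $m\ge0$. For $m\le10$ these modes lie outside $\cS$, so they do not occur in~$q$. For $m=11$ we get $k_*$, which does not occur in~$\psi$. Denoting the coefficients of $\ii\psi$ by $\psi_m$ we find $\psi_0=1$,
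\[
  (1+m\beta)\,\psi_m=-t\,(1+(m-2)\mu)\,\psi_{m-1},\qquad 1\le m\le10,
\]
and $q_{k_*}=-t\,(1+9\mu)\,\psi_{10}$. This gives $q_{k_*}=\kappa t^{11}$.
\end{proof}

\section{Outline of Proof and Step Lemma}

The renormalization operator is
\[
  \cR=\cL\circ\cE .
\]
It is holomorphic on the ball $\|P\|_\ell<n^{-4}$. For real $P$ the diffeomorphism $F=(I+u)\circ A^{-1}$ satisfies
\begin{equation}\label{ren}
  F^*(N+P)=\beta\,(N+\cR P).
\end{equation}
In the usual KAM situation $\cR^\nu P$ tends to zero rapidly. We look for orbits that stay small without tending to zero.

The mechanism is as follows. Suppose that
\[
  P\approx2\sum_{i=0}^{n-1}\lambda^{-i}a_i\cos x_i\cdot v .
\]
Then $\cE$ removes the mode $\cos x_0$, and in doing so it creates the resonant mode $\cos(x_0+11x_1)$. The rescaling moves every other cosine down by one place and puts the new mode in the last place. So $\cR$ acts approximately by
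\[
  (a_0,\dots,a_{n-1})\mapsto(a_1,\dots,a_{n-1},\ \kappa\lambda^{n-11}a_0a_1^{11}).
\]
This map has a fixed point with all entries equal to the real number $a$ defined by
\[
  \kappa\lambda^{n-11}a^{11}=1 .
\]
The small divisor $\beta^n$ makes $a$ exponentially small. Indeed, by \eqref{lam} the quotient $|a|/\ep$ is comparable to $n^{1/11}$.

To control everything else we consider even functions of the form
\begin{equation}\label{form}
  p=y+2a\sum_{i=0}^{n-1}\lambda^{-i}\e^{\alpha_i}\cos x_i+g ,
\end{equation}
where $y$ is a constant and $g$ contains only modes with $|k|\ge2$. We let $z=(y,\alpha,g)$ vary in the complex domain
\[
  \cD:\qquad |y|<\ep^{3/2},\qquad |\alpha_i|<1,\qquad \|g\|_\ell<\ep^{3/2}.
\]

\begin{step}
For $z\in\cD$ we have $\|pv\|_\ell=O(\ep^{0.01})$ and $\cR(pv)=p^+v$, where $p^+$ has the form \eqref{form} with
\begin{align*}
  y^+&=\lambda y+\sigma,\\
  \alpha^+_{i-1}&=\alpha_i+\rho_i,\qquad 1\le i\le n-1,\\
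  \alpha^+_{n-1}&=\alpha_0+11\alpha_1+\rho_0 .
\end{align*}
The terms $\sigma$, $\rho_i$ and $g^+$ are holomorphic on $\cD$ and commute with complex conjugation, and
\[
  \sigma=O(\ep^2),\qquad \rho_i=O(\ep^{1/4}),\qquad
  \|g^+\|_\ell\le0.9\,\|g\|_\ell+O(\ep^2).
\]
The associated transformation $I+\phi v$ satisfies
\begin{equation}\label{phi}
  |\phi-2a\e^{\alpha_0}\sin x_0|_0=O(\ep^{3/2}).
\end{equation}
\end{step}

\begin{proof}
We drop the factor $v$ and let $\cE$, $\cF$ and $\cQ$ act on functions. Write $p=p^0+r$ with $r=y+g$. By \eqref{lam},
\[
  \|p^0\|_{\ell_3}=O(\ep^{0.01}),\qquad \|p^0-Mp^0\|_{\ell_3}=O(\ep),
\]
the latter because the weights do not involve~$k_0$. The same bounds hold for $p^0+tr$ with the weight $\ell$, as long as $|t|\le\ep^{-1/2}$. Lemma~\ref{mean} thus gives
\begin{equation}\label{e1}
  |\cQ(p^0)|_{\ell_3}=O(\ep^2),\qquad |\cF(p^0+tr)|_\ell=O(\ep),\qquad |\cQ(p^0+tr)|_\ell=O(\ep^2).
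\end{equation}
By the Schwarz lemma in the variable $t$,
\begin{equation}\label{e2}
  |\cF(p)-\cF(p^0)|_\ell=O(\ep^{3/2}),\qquad |\cQ(p)-\cQ(p^0)|_\ell=O(\ep^{5/2}).
\end{equation}
We now go through the components of
\[
  p^+=\lambda\,\bigl(Mp+\cF(p)+\cQ(p)\bigr)\circ A^{-1}.
\]

All modes of $\cF(p)$ have $k_0\ne0$, so they gain a factor $\ep$ in Lemma~\ref{shift}. By \eqref{e1}, both $\cF(p)$ and $\cQ(p)$ therefore contribute $O(\ep^2)$ to $\|p^+\|_\ell$. This gives the bound for~$\sigma$. The only other contribution to $g^+$ comes from $Mg$, whose modes have $[k]\ge2$. As $0.28^2|\lambda|<0.9$, this gives the bound for~$g^+$.

For $1\le i\le n-1$ the mode $\one_{i-1}$ of $p^+$ comes from the mode~$\one_i$. Hence
\[
  a\e^{\alpha^+_{i-1}}=a\e^{\alpha_i}+\lambda^i\cQ(p)_{\one_i}.
\]
By \eqref{e1}, \eqref{e2} and Lemma~\ref{weight},
\[
  \cQ(p)_{\one_i}=O(\ep^{2+0.99+11i/n})+O(\ep^{2.5+0.99+8.8i/n}).
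\]
With \eqref{lam} we get $\lambda^i\cQ(p)_{\one_i}/a=O(\ep^{0.29})$. Taking the principal logarithm defines $\rho_i$ and gives its bound.

The mode $\one_{n-1}$ of $p^+$ comes from $k_*$, so
\[
  a\e^{\alpha^+_{n-1}}=\lambda^n\cF(p)_{k_*}.
\]
We have $\ell(k_*)\ge10.89$. So \eqref{e2} and Lemma~\ref{coef} give
\[
  \cF(p)_{k_*}=\cF(p^0)_{k_*}+O(\ep^{12.39})
  =\kappa\lambda^{-11}a^{12}\e^{\alpha_0+11\alpha_1}+O(\ep^{12.39}).
\]
By the definition of $a$ this means that $\e^{\alpha^+_{n-1}}=\e^{\alpha_0+11\alpha_1}+O(\ep^{0.39})$, which defines $\rho_0$ and gives its bound.

Finally, $\|p\|_0=O(\ep)$. Lemma~\ref{elim} with $w=0$ shows that, in the norm $|\cdot|_0$,
\[
  \partial_\omega\phi=(I-\Pi)p+O(\ep^2)=2a\e^{\alpha_0}\cos x_0+O(\ep^{3/2}).
\]
As $\omega_0=1$ and the divisors outside $\cS$ exceed $n^{-2}$, this proves~\eqref{phi}.
\end{proof}

\section{Iteration}

The map $z\mapsto z^+$ is unstable in the direction of $y$ and in all but one of the directions of~$\alpha$. So we do not iterate it forward, but construct a whole orbit at once. We use the theorem of Earle and Hamilton~\cite{EH}: a holomorphic map from the open unit ball of a complex Banach space into a concentric ball of smaller radius has exactly one fixed point.

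\begin{iter}
There is a sequence of real points $z_\nu\in\cD$, $\nu\ge0$, with $z_\nu^+=z_{\nu+1}$ and $g_0=0$. There is also a real point $z_*\in\cD$ with $z_*^+=z_*$.
\end{iter}

\begin{proof}
Let $r_0=1$, and $r_i=(n+i)/2n$ for $1\le i\le n-1$. Give $z=(y,\alpha,g)$ the norm
\[
  \max\bigl(\ep^{-3/2}|y|,\ \max_i|\alpha_i|/r_i,\ \ep^{-3/2}\|g\|_\ell\bigr),
\]
so that the open unit ball lies in~$\cD$. Give sequences the corresponding supremum norm. On their open unit ball we define a map $(z_\nu)\mapsto(\hat z_\nu)$ by
\begin{align*}
  \hat y_\nu&=\bigl(y_{\nu+1}-\sigma(z_\nu)\bigr)/\lambda,\\
  \hat\alpha_{\nu,1}&=\bigl(\alpha_{\nu+1,n-1}-\alpha_{\nu,0}-\rho_0(z_\nu)\bigr)/11,\\
  \hat\alpha_{\nu,i}&=\alpha_{\nu+1,i-1}-\rho_i(z_\nu),\qquad 2\le i\le n-1,\\
  \hat\alpha_{\nu+1,0}&=\alpha_{\nu,1}+\rho_1(z_\nu),\\
  \hat g_{\nu+1}&=g^+(z_\nu)
\end{align*}
for $\nu\ge0$, together with $\hat\alpha_{0,0}=0$ and $\hat g_0=0$. Its fixed points are sequences with $z_\nu^+=z_{\nu+1}$ and $g_0=0$.

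By the Step Lemma the five right hand sides are bounded by
\[
  \ep^{3/2}/2,\qquad 1/4,\qquad r_i-1/4n,\qquad 3/4,\qquad 0.95\,\ep^{3/2},
\]
respectively. So the image lies in the ball of radius $1-1/4n$. The map is holomorphic, since it is bounded and each of its components is holomorphic. Hence it has exactly one fixed point. It commutes with complex conjugation, so this fixed point is real.

The same argument without the index $\nu$ and without the two initial conditions yields~$z_*$.
\end{proof}

\section{Convergence}

The Critical KAM Theorem follows from the next lemma, applied to the sequence with $g_0=0$. The coefficients of $p_0$ are $O(\ep)$, and hence less than $\e^{-n/5}$ in modulus.

\begin{lem}\label{crit}
Let $z_\nu\in\cD$ be real points with $z_\nu^+=z_{\nu+1}$ for all $\nu\ge0$, and let $p_\nu$ be the corresponding functions. Then $X=N+p_0v$ is critical.
\end{lem}

\begin{proof}
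We work on the covering space $\R^n$. Let $I+\phi_\nu v$ be the transformation associated with $p_\nu$, and set
\[
  \Phi_\nu=A^{-\nu}\circ(I+\phi_\nu v)\circ A^\nu=I+\mu^{-\nu}(\phi_\nu\circ A^\nu)\,v,
  \qquad
  \Psi_\nu=\Phi_0\circ\dots\circ\Phi_{\nu-1}.
\]
Repeated use of \eqref{ren} gives
\begin{equation}\label{pull}
  \Psi_\nu^*X=N+\lambda^{-\nu}(p_\nu\circ A^\nu)\,v .
\end{equation}
The map $\Phi_\nu$ preserves every line parallel to $v$, and moves points by $O(\ep)\mu^{-\nu}$. Its derivative along these lines is $1+(\partial_v\phi_\nu)\circ A^\nu$. By \eqref{phi} this is $1+O(\ep)$, so it lies between $\e^{-\eta}$ and $\e^{\eta}$ with
\[
  \eta=\e^{-n/5}\log\mu .
\]

\emph{The conjugacy.} It follows that
\[
  \sup|\Psi_{\nu+1}-\Psi_\nu|\le C(\e^\eta/\mu)^\nu,\qquad
  \sup|\Psi_{\nu+1}^{-1}-\Psi_\nu^{-1}|\le C\mu^{-\nu}.
\]
So $\Psi_\nu$ and $\Psi_\nu^{-1}$ converge uniformly to a homeomorphism $\Psi$ and its inverse, both of which descend to~$\T^n$. The vector fields \eqref{pull} converge uniformly to~$N$. Hence their flows $\Psi_\nu^{-1}\circ\varphi^t\circ\Psi_\nu$ converge to the linear flow. This proves~(i).

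\emph{H\"older continuity.} We have $D\Phi_\nu=I+v\,\xi_\nu$ with the row vector $\xi_\nu=\mu^{-\nu}(D\phi_\nu\circ A^\nu)A^\nu$. As $A$ is diagonalizable with spectral radius $\mu$, we have $|\xi_\nu|\le C$. Therefore
\[
  \sup|D\Psi_{\nu+1}|\le\sup|D\Psi_\nu|+C\sup|D\Psi_\nu\cdot v|
  \le\sup|D\Psi_\nu|+C\e^{\eta\nu},
\]
and so $|D\Psi_\nu|\le C\e^{\eta\nu}$. The matrices $D\Phi_\nu^{-1}$ have the same form and bounds, and the order of the factors plays no role in this estimate. So also $|D\Psi_\nu^{-1}|\le C\e^{\eta\nu}$. If $\mu^{-\nu-1}<|x-x'|\le\mu^{-\nu}$, we compare $\Psi$ with $\Psi_\nu$ and get
\[
  |\Psi^{\pm1}(x)-\Psi^{\pm1}(x')|\le C(\e^\eta/\mu)^\nu\le C|x-x'|^{1-\eta/\log\mu}.
\]
This proves (ii).

\emph{Singularity.} Define difference quotients $d_\nu(x)>0$ by
\[
  \Psi(x+\mu^{-\nu}v)-\Psi(x)=d_\nu(x)\,\mu^{-\nu}v .
\]
The map $\Theta_j=\Psi_j^{-1}\circ\Psi$ is the infinite composition $\Phi_j\circ\Phi_{j+1}\circ\cdots$. It moves points along $v$ by $O(\ep)\mu^{-j}$, since $1/(\mu-1)\le n$.

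Let $J$ be the segment from $x$ to $x+\mu^{-\nu}v$, and measure lengths in units of~$v$. Then $\Theta_\nu J$ has length $(1+O(\ep))\mu^{-\nu}$. For $j<\nu$ the segment $A^j\Theta_{j+1}J$ thus has length at most $2(\e^\eta/\mu)^{\nu-j}$. So the derivative of $\Phi_j$ along $\Theta_{j+1}J$ varies by at most $C(\e^\eta/\mu)^{\nu-j}$, and the sum of these numbers over $j<\nu$ is bounded. Consequently,
\begin{equation}\label{sum}
  \Bigl|\log d_\nu(x)-\sum_{j<\nu}s_j(x)\Bigr|\le C,\qquad
  s_j(x)=\log\bigl(1+\partial_v\phi_j(A^j\Theta_{j+1}x)\bigr).
\end{equation}
Now $A^j\Theta_{j+1}x=A^jx+O(\ep)$ and $v_0=1$. So \eqref{phi} gives
\[
  s_j(x)=2a\e^{\alpha_{j,0}}\cos(A^jx)_0+O(\ep^{3/2}).
\]
Whenever $\cos(A^jx)_0\ge1/2$, this has the sign of $a$ and modulus at least $|a|/4$.

The automorphism $A$ is ergodic. So for almost every $x$ the points $A^jx$ are dense in $\T^n$, and stay close to the fixed point $0$ for arbitrarily long stretches of time. For such $x$ the sums in \eqref{sum} are unbounded, and $d_\nu(x)$ cannot have a finite positive limit.

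On the other hand, $\Psi$ is an increasing map of each line parallel to~$v$. By the theorems of Lebesgue and Fubini it has a finite derivative in this direction almost everywhere. So the periodic Borel set $Z$ on which this derivative is zero has full measure. Its image $\Psi(Z)$ meets each of these lines in a set of length zero, and is therefore a null set. This proves~(iii).
\end{proof}

Together with $X$, all the vector fields
\[
  \beta^\nu(A^\nu)^*X=N+\lambda^{-\nu}(p_0\circ A^\nu)\,v
\]
are critical, with conjugacies $A^{-\nu}\circ\Psi\circ A^\nu$. Their $C^r$-distance from $N$ is at most $C(b\mu^{r-1})^\nu$. As $12^{0.96}<11$, this tends to zero for $r\le0.96\,n$, as claimed in the introduction.

\begin{proof}[Proof of the Corollary]
Let $\varphi^t$ be the flow of the vector field in the Critical KAM Theorem. This vector field is entire, so $\varphi^t$ tends to the identity on every complex strip as $t\to0$. The map $\varphi^t$ is conjugate by $\Psi$ to the translation by~$t\omega$.

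For fixed $k\ne0$, the set of $t\in(0,1)$ such that $|t\ip{k,\omega}-2\pi m|<|k|^{-n-1}$ for some integer $m\ne0$ has measure at most $C|k|^{-n-1}$. These measures are summable over $k$, and the case $m=0$ is covered by Lemma~\ref{roots}. So the translation is diophantine for almost every~$t$. For such $t$ the map $\varphi^t$ is uniquely ergodic, and its invariant measure is the singular measure in~(iii).
\end{proof}

\section{Persistence}

Let $\mathcal B$ be the Banach space of all real vector fields with $\|P\|_\ell<\infty$. They need no longer be even or parallel to~$v$. The point $z_*$ of the Iterative Lemma gives a fixed point $P_*$ of $\cR$ in~$\mathcal B$. By Lemma~\ref{crit} the vector field $X_*=N+P_*$ is critical. By \eqref{ren} it is also self-similar: there is an analytic diffeomorphism $F_*$ with $F_*^*X_*=\beta X_*$.

\begin{lem}\label{stable}
There is an analytic submanifold $\cW\subset\mathcal B$ of finite codimension through $P_*$ such that $N+P$ is $C^1$-conjugate to $X_*$ for every $P\in\cW$.
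\end{lem}

\begin{proof}
By Lemma~\ref{elim} there is a bound $K\ge2$ for the first and second derivatives of the maps $F$ and $F^{-1}$ in \eqref{ren}, valid for all real $P$ with $\|P\|_\ell<n^{-4}$. The derivative $D\cR(P_*)$ is compact, since $\cL$ is. So we can choose $0<\theta<K^{-4}$ such that it has no spectrum on the circle of radius~$\theta$. The range of the spectral projection $\pi$ for the interior of this circle has finite codimension.

We take for $\cW$ the corresponding strong stable manifold, constructed as in Irwin~\cite{Ir}. On the space of sequences $\xi=(\xi_\nu)_{\nu\ge0}$ in $\mathcal B$ with the norm $\sup\theta^{-\nu}\|\xi_\nu\|_\ell$ consider the map
\[
  \xi\mapsto\Bigl(\bigl(P_*+\xi_{\nu+1}-\cR(P_*+\xi_\nu)\bigr)_{\nu\ge0},\ \pi\xi_0\Bigr).
\]
It is analytic near $0$. Its derivative at $0$ is invertible, as one sees by solving the linear recursion forward in the range of $\pi$ and backward in its kernel. By the inverse function theorem, the points $P_*+\xi_0$ for which $\xi$ is small and the first component vanishes form an analytic graph $\cW$ over a neighbourhood of $0$ in the range of~$\pi$. For $P\in\cW$ we have $\|\cR^\nu P-P_*\|_\ell\le C\theta^\nu$.

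Fix such a $P$. Let $X_\nu=N+\cR^\nu P$, and let $F_\nu$ be the diffeomorphisms from \eqref{ren} with $F_\nu^*X_\nu=\beta X_{\nu+1}$. Set
\[
  H_\nu=F_0\circ\dots\circ F_{\nu-1}\circ F_*^{-\nu}.
\]
Then $H_{\nu+1}$ arises from $H_\nu$ by inserting the map $F_\nu\circ F_*^{-1}$ in the middle. This map is $C\theta^\nu$-close to the identity in $C^1$, and so is its inverse. A composition of $\nu$ of our maps has first derivatives bounded by $K^\nu$ and second derivatives bounded by $K^{3\nu}$. Therefore
\[
  \|H_{\nu+1}-H_\nu\|_{C^1}+\|H_{\nu+1}^{-1}-H_\nu^{-1}\|_{C^1}\le C(K^4\theta)^\nu ,
\]
and the $H_\nu$ converge in $C^1$ to a diffeomorphism~$H$. Moreover,
\[
  H_\nu^*X_0=X_*+\beta^\nu(F_*^{-\nu})^*(X_\nu-X_*),
\]
and the last term is bounded by $C(K\theta)^\nu$. Hence $H^*X_0=X_*$.
\end{proof}

\begin{proof}[Proof of the Persistence Theorem]
Criticality is preserved by $C^1$-conjugacies, so $N+P$ is critical for all $P\in\cW$. Trigonometric polynomials are dense in~$\mathcal B$. So the tangent space of $\cW$ at $P_*$ has a finite dimensional complement $E$ consisting of trigonometric polynomials. By the implicit function theorem there is an analytic map $U$ from an open neighbourhood of $P_*$ to $E$ such that $P'-U(P')\in\cW$ for all $P'$ in this neighbourhood.

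Fix a trigonometric polynomial $P'$ there, and set
\[
  P=P'-U(P'),\qquad Y=U(P'+Q)-U(P').
\]
Then $P+Q-Y\in\cW$ whenever $\|Q\|_\ell$ is small. As $\ell(k)\le10|k|$, this norm is bounded by a multiple of the supremum norm on a sufficiently wide strip.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ar} V.\,I. Arnold, Small denominators I. Mappings of the circle onto itself. \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 25 (1961), 21--86.

\bibitem{CEL} P. Collet, J.-P. Eckmann and O.\,E. Lanford III, Universal properties of maps on an interval. \emph{Comm. Math. Phys.} 76 (1980), 211--254.

\bibitem{EH} C.\,J. Earle and R.\,S. Hamilton, A fixed point theorem for holomorphic mappings. \emph{Proc. Sympos. Pure Math.} 16 (1970), 61--65.

\bibitem{ED} D.\,F. Escande and F. Doveil, Renormalization method for computing the threshold of the large-scale stochastic instability in two degrees of freedom Hamiltonian systems. \emph{J. Stat. Phys.} 26 (1981), 257--284.

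\bibitem{FK} B. Fayad and R. Krikorian, Some questions around quasi-periodic dynamics. arXiv:1809.10375.

\bibitem{H79} M.\,R. Herman, Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations. \emph{Publ. Math. IH\'ES} 49 (1979), 5--233.

\bibitem{H83} M.\,R. Herman, Une m\'ethode pour minorer les exposants de Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme d'Arnold et de Moser sur le tore de dimension~2. \emph{Comment. Math. Helv.} 58 (1983), 453--502.

\bibitem{Ir} M.\,C. Irwin, On the stable manifold theorem. \emph{Bull. London Math. Soc.} 2 (1970), 196--198.

\bibitem{Kh} K.\,M. Khanin, Universal estimates for critical circle mappings. \emph{Chaos} 1 (1991), 181--186.

\bibitem{K99} H. Koch, A renormalization group for Hamiltonians, with applications to KAM tori. \emph{Ergodic Theory Dynam. Systems} 19 (1999), 475--521.

\bibitem{K04} H. Koch, A renormalization group fixed point associated with the breakup of golden invariant tori. \emph{Discrete Contin. Dyn. Syst.} 11 (2004), 881--909.

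\bibitem{K08} H. Koch, Existence of critical invariant tori. \emph{Ergodic Theory Dynam. Systems} 28 (2008), 1879--1894.

\bibitem{LD} J. Lopes Dias, Renormalization of flows on the multidimensional torus close to a KT frequency vector. \emph{Nonlinearity} 15 (2002), 647--664.

\bibitem{Ma} R.\,S. MacKay, A renormalisation approach to invariant circles in area-preserving maps. \emph{Physica D} 7 (1983), 283--300.

\bibitem{Mc} P. McSwiggen, Diffeomorphisms of the $k$-torus with wandering domains. \emph{Ergodic Theory Dynam. Systems} 15 (1995), 1189--1205.

\bibitem{Mo} J. Moser, A rapidly convergent iteration method and non-linear differential equations II. \emph{Ann. Scuola Norm. Sup. Pisa} 20 (1966), 499--535.

\bibitem{PS} A. Passeggi and M. Sambarino, Examples of minimal diffeomorphisms on $\T^2$ semiconjugated to an ergodic translation. arXiv:1009.0485.

\bibitem{Pa} J. Paulusch, Linearization of vector fields on the $n$-torus of class $C^n$ with Dini continuous highest derivatives. arXiv:2611.36224.

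\bibitem{Po} J. P\"oschel, KAM below $C^n$. arXiv:2104.01866.

\bibitem{WY} J. Wang and H. Yang, A question of Norton--Sullivan in the analytic case. arXiv:1809.07284.

\bibitem{Yo} J.-C. Yoccoz, Conjugaison diff\'erentiable des diff\'eomorphismes du cercle dont le nombre de rotation v\'erifie une condition diophantienne. \emph{Ann. Sci. \'Ecole Norm. Sup.} 17 (1984), 333--359.

\end{thebibliography}

\end{document}
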